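\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\J}{\mathcal{J}}
\newcommand{\dM}{\,{\rm d}M}
\newcommand{\dd}{{\rm d}}
\DeclareMathOperator\dv{div}
\DeclareMathOperator\dist{dist}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Disjoint minimal graphs and a conjecture of Meeks]{Disjoint minimal graphs over Cartan--Hadamard surfaces and a conjecture of Meeks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of minimal graphs with zero boundary values over pairwise disjoint domains of a Cartan--Hadamard surface of finite total curvature $-\tau$. In the first part we show that this number is less than $3+3\tau/2\pi$. In the second part we show that it is less than $2+\tau/\pi$ if the graphs grow sublinearly, and that this bound is sharp. In the Euclidean plane the two theorems allow at most two graphs and at most one graph, respectively. This proves both statements of the Connected Graph Conjecture of Meeks.
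\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $M$ be a Cartan--Hadamard surface with Gaussian curvature $K_M$, and let $\Omega\subset M$ be a domain. The graph of $u\colon\Omega\to\R$ is minimal in $M\times\R$ if
\begin{equation}\label{MSE}
\dv\frac{\nabla u}{W}=0,\qquad W=\sqrt{1+|\nabla u|^2}.
\end{equation}
By a \emph{family of $k$ disjoint minimal graphs} we mean pairwise disjoint domains $\Omega_1,\dots,\Omega_k$ together with solutions $u_i\in C^2(\Omega_i)\cap C(\bar\Omega_i)$ of \eqref{MSE} such that $u_i\not\equiv0$ and $u_i=0$ on $\p\Omega_i$. Nothing is assumed about the topology of the domains or the regularity of their boundaries. After a change of sign and passage to a component of $\{u_i>0\}$, we may and do suppose that $u_i>0$. The largest possible $k$ measures how much freedom the equation leaves at infinity.

When the curvature is sufficiently negative this freedom is unlimited. Nelli and Rosenberg \cite{NR} solved the asymptotic Dirichlet problem over $\HH^2$, and it follows by odd reflection that every half-plane of $\HH^2$ carries a bounded solution with zero boundary values. G\'alvez and Rosenberg \cite{GR} solved the problem over surfaces with $K_M\le-a^2<0$. Casteras, Heinonen, Holopainen, and Lira \cite{CHHL} solved it for Killing graphs of prescribed mean curvature in warped products, with curvature allowed to decay quadratically. In the present paper we study the opposite regime, that of finite total curvature, where there are no non-zero bounded solutions with zero boundary values.

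The basic case is $M=\R^2$. Nitsche \cite{Nitsche} showed that a sector of opening less than $\pi$ carries no non-zero solution with zero boundary values, and Collin and Krust \cite{CK} showed that such a solution is unbounded on any proper domain. The harmonic function $\operatorname{Re}z^k$ has $2k$ nodal domains, so there is no bound on the number of disjoint harmonic graphs. Meeks conjectured that minimal graphs behave quite differently. His \emph{Connected Graph Conjecture}, which appears in the list of open problems in \cite{MP}, has two statements:
\begin{enumerate}
\item[(a)] a minimal graph with zero boundary values over a proper, possibly disconnected, open subset of $\R^2$ has at most two non-planar components;
\item[(b)] if such a graph has sublinear growth and no planar components, then it is connected.
\end{enumerate}

Meeks and Rosenberg proved that the number of components is finite when the gradient is bounded, as a step in their work on the uniqueness of the helicoid \cite{MR}. Li and Wang \cite{LW} removed the gradient bound and gave an explicit estimate in every dimension. Spruck \cite{Sp02} obtained results towards the conjecture under additional hypotheses on the graphs, and Weitsman \cite{We} related the order of growth to the opening of the domain. The best general bound known to us is that of Tkachev \cite{Tk}, who proved that $k\le3$ in the plane.

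We prove (a) and (b). As in Carleman's method for harmonic functions, we show that each graph needs a definite opening angle in a logarithmic average over all scales. The new point is to treat the conjugate function of $u$, familiar from the work of Jenkins and Serrin \cite{JS}, as a second unknown. We then look for a calibration, in the sense of classical field theory, that depends on both unknowns.

Let us fix the notation. We assume throughout that
\[
\tau=\int_M|K_M|\dM<\infty,\qquad\text{and we put}\qquad\Theta=2\pi+\tau .
\]
Let $r$ be the distance to a point $o\in M$, and let $B_R=\{r<R\}$. The Gauss--Bonnet formula and Laplace comparison give
\begin{equation}\label{geom}
|\p B_R|\le\Theta R,\qquad \int_{B_R\setminus B_{r_1}}\frac{\dd M}{r^2}\le\Theta\log\frac R{r_1},\qquad \dv\frac{\nabla r}{r}\ge0 .
\end{equation}
Let $(e_1,e_2)$ be the positive orthonormal frame with $e_1=\nabla r$, and let $(e^1,e^2)$ be the dual frame. We put $t=\log r$. For a function $g$ we write $g_t=r\,e_1(g)$ and $g_\theta=r\,e_2(g)$. To a vector $\xi=(\xi_1,\xi_2)$ we attach
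\[
W=\sqrt{1+|\xi|^2},\qquad n=(n_1,n_2)=\xi/W,\qquad n_3=1/W,
\]
so that $|n|^2+n_3^2=1$.

If $u$ solves \eqref{MSE} in a simply connected domain and $\xi=\nabla u$, then the form $n_1e^2-n_2e^1$ is closed. Its primitive $\psi$ is the conjugate function, and $|\nabla\psi|=|n|<1$. The scale invariant unknowns
\[
m=\frac ur,\qquad f=\frac\psi r
\]
satisfy
\begin{equation}\label{derivs}
m_t=\xi_1-m,\qquad m_\theta=\xi_2,\qquad f_t=-(n_2+f),\qquad f_\theta=n_1 .
\end{equation}
Given functions $\alpha,\beta,c$ of $(m,f)$, we consider the expression
\[
1-\alpha_\theta+\beta_t+c\,(m_tf_\theta-m_\theta f_t).
\]
In the plane, all of its terms except the first integrate against $\dd M/r^2$ to boundary terms. By \eqref{derivs} it equals
\begin{equation}\label{Jdef}
\begin{split}
\J={}&1-\alpha_m\xi_2-\alpha_fn_1+\beta_m(\xi_1-m)-\beta_f(n_2+f)\\
&+c\,(\xi\cdot n-mn_1+f\xi_2).
\end{split}
\end{equation}
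From now on we regard $\J$ as a function of the independent variables $(m,f)$ and $\xi\in\R^2$.

\section{Main results}

Our first theorem requires no assumption on growth.

\begin{thm}\label{main1}
Let $M$ be a Cartan--Hadamard surface with $\tau=\int_M|K_M|\dM<\infty$. Every family of $k$ disjoint minimal graphs over $M$ satisfies
\[
k<3+\frac{3\tau}{2\pi}.
\]
\end{thm}

For graphs of sublinear growth we obtain the optimal count.

\begin{thm}\label{main2}
Let $M$ be as in Theorem \ref{main1}. Suppose that a family of $k$ disjoint minimal graphs over $M$ satisfies $\sup_{\Omega_i\cap B_R}|u_i|=o(R)$ as $R\to\infty$, for every $i$. Then
\[
k<2+\frac\tau\pi .
\]
\end{thm}

The case $\tau=0$ is the conjecture of Meeks.

\begin{cor}\label{meeks}
Let $u$ be a solution of the minimal surface equation in an open set $\Omega\subsetneq\R^2$, with zero boundary values. Then $\Omega$ has at most two components on which $u\not\equiv0$. If $u(x)=o(|x|)$ as $|x|\to\infty$, then there is at most one such component.
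\end{cor}

The main step towards Theorem \ref{main1} is to find $\alpha,\beta,c$ for which $\J\ge0$ everywhere, $\beta=0$ on $\{m=0\}$, and $\alpha=\pm\vartheta_0$ on the two halves of this line, where $\vartheta_0>\pi/3$. This is done in Section \ref{sec-cal}. To have a well behaved conjugate function, in Section \ref{sec-bar} we replace each graph by a barrier defined on a simply connected polygon. Stokes' theorem then shows, in Section \ref{sec-count}, that each polygon has mean opening at least $2\vartheta_0>2\pi/3$.

The barriers need not be small at intermediate scales, so Theorem \ref{main2} requires a different argument. In Section \ref{sec-sub} we use a calibration that is exact for small slopes, and we replace $\psi$ by the flux through the level curves of $u$.

\begin{rem}
Both bounds in Corollary \ref{meeks} are attained: the first by two tilted half-planes, and the second by half of a catenoid. For each $\gamma\in(1,2)$ there is a minimal graph with zero boundary values and growth $|x|^{1/\gamma}$ over a domain asymptotic to a sector of opening $\gamma\pi$; see \cite{LuW}. Placing such graphs in the end of a smoothed flat cone of angle $\Theta$ shows that Theorem \ref{main2} is sharp for every $\tau$. We do not claim that the coefficient of $\tau$ in Theorem \ref{main1} is optimal. Our method does not address bases of higher dimension.
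\end{rem}

\section{Calibration inequalities}\label{sec-cal}

Throughout this section $m\ge0$, $(m,f)\ne(0,0)$, and
\[
\rho=\sqrt{m^2+f^2},\qquad S=\sqrt{1+m^2},\qquad F=\sqrt{1-f^2},
\]
the last one for $|f|<1$ only. Dividing \eqref{Jdef} by $W$ gives
\begin{equation}\label{JW}
\J/W=j\,n_3+c|n|^2-(P+n_3Q)\cdot n,
\end{equation}
where
\[
j=1-m\beta_m-f\beta_f,\qquad P=(-\beta_m,\ \alpha_m-cf),\qquad Q=(\alpha_f+cm,\ \beta_f).
\]
We set
\[
E=(n_1-mn_3)^2+(n_2+f)^2 .
\]
Expanding the squares and using $|n|^2=1-n_3^2$, we find
\begin{equation}\label{basic}
(1+f^2)|n|^2+2fn_2-2mn_1n_3=E-\rho^2n_3^2 .
\end{equation}
For $|f|<1$ we define $\vartheta\in[-\pi/2,\pi/2]$ by
\[
\sin\vartheta=\frac{fS}{\rho},\qquad\cos\vartheta=\frac{mF}{\rho}.
\]
This function is smooth, and
\begin{equation}\label{dtheta}
\vartheta_m=-\frac{fF}{S\rho^2},\qquad\vartheta_f=\frac{mS}{F\rho^2}.
\end{equation}
For a linear function on a Euclidean half-plane, of any slope, $\vartheta$ is the polar angle measured from the direction of steepest ascent.

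\subsection{Small slopes}

We first choose
\begin{equation}\label{cal-small}
\alpha=\vartheta,\qquad\beta=\log S,\qquad c=\frac{1-m^2}{FS\rho^2}.
\end{equation}
By \eqref{JW} and \eqref{dtheta},
\[
FS\rho^2\,\frac{\J}{W}=\frac{F\rho^2}{S}(n_3+mn_1)+(1-m^2)|n|^2+f(2-\rho^2)n_2-2mn_1n_3 .
\]
Put $p=(mn_1+n_3)/S$ and $q=(n_1-mn_3)/S$. Then $p^2+q^2+n_2^2=1$. Since $1-m^2=1+f^2-\rho^2$, the identity \eqref{basic} yields
\[
FS\rho^2\,\frac{\J}{W}=E-\rho^2(1-Fp+fn_2).
\]
Let $\sigma^2=q^2+(n_2+f)^2$. Then $\sigma^2\le E$ and
\[
2(1-Fp+fn_2)=(p-F)^2+\sigma^2 .
\]
Now suppose that $\rho\le1/4$. Since $n_3>0$, we have $p\ge-m$, and so $p+F\ge5/8$. By the Cauchy--Schwarz inequality,
\[
|F^2-p^2|=|q^2+(n_2+f)(n_2-f)|\le\sigma(1+|f|)\le\tfrac54\sigma .
\]
Hence $|p-F|\le2\sigma$, and $\rho^2(1-Fp+fn_2)\le\frac5{32}\sigma^2\le E$. We have proved the following.

\begin{lem}\label{lem-small}
With the choice \eqref{cal-small}, we have $\J\ge0$ for all $\xi\in\R^2$ whenever $0<\rho\le1/4$. In this range, moreover, $c\ge1/(2\rho^2)$.
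\end{lem}

\subsection{Arbitrary slopes}

We fix
\[
f_0=\frac{13}{15},\qquad\vartheta_0=\arcsin f_0 .
\]
Since $4\cdot13^2=676>675=3\cdot15^2$, we have $\vartheta_0>\pi/3$. Let
\[
\beta_1(f)=\begin{cases}\dfrac12\log\dfrac{1-f^2}{1-f_0^2},&|f|\le f_0,\\[2mm]0,&|f|\ge f_0,\end{cases}
\qquad\qquad\beta_2(m,f)=\frac43\arccos\frac{|f|}\rho .
\]
Consider the two relatively open sets
\[
H_1=\{|f|S<f_0\rho\},\qquad H_2=\{\beta_2<\beta_1\}.
\]
Both lie in the strip $\{|f|<f_0\}$, because $f^2S^2-f_0^2\rho^2=f^2(1-f_0^2)+m^2(f^2-f_0^2)$. Where $|f|S\le f_0\rho$ we have $|f|\le f_0\rho$, and therefore
\[
\beta_2\ge\tfrac43\arccos\tfrac{13}{15}>0.696>\log\tfrac{15}{\sqrt{56}}=\max\beta_1 .
\]
(The two constants are $0.6964\ldots$ and $0.6953\ldots$.) Thus $H_2$ does not meet the closure of $H_1$. We define
\begin{equation}\label{cal-big}
\alpha=\begin{cases}\vartheta&\text{in }H_1,\\ \vartheta_0\operatorname{sgn}f&\text{elsewhere,}\end{cases}
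\qquad\beta=\min(\beta_1,\beta_2),\qquad
c=\begin{cases}\dfrac{1+f^2}{FS\rho^2}&\text{in }H_1,\\[3mm]\dfrac7{3\rho^2}&\text{in }H_2,\\[2mm]0&\text{elsewhere.}\end{cases}
\end{equation}
The functions $\alpha$ and $\beta$ are locally Lipschitz. All three functions are smooth away from the curves $|f|S=f_0\rho$, $\beta_1=\beta_2$, and $|f|=f_0$. We check that $\J\ge0$ in each region.

\emph{The region $H_1$.} Here $\beta_m=0$, $\beta_f=-f/F^2$, and $j=1/F^2$. From \eqref{JW}, \eqref{dtheta}, and \eqref{basic} we get
\begin{align*}
FS\rho^2\,\frac\J W&=\frac{S\rho^2}{F}n_3(1+fn_2)+(1+f^2)|n|^2+2fn_2-m(2+\rho^2)n_1n_3\\
&=E+\rho^2n_3\Big(\frac SF(1+fn_2)-mn_1-n_3\Big).
\end{align*}
The Cauchy--Schwarz inequality gives
\[
mn_1+n_3\le S\sqrt{1-n_2^2}\qquad\text{and}\qquad F\sqrt{1-n_2^2}\le1+fn_2 .
\]
So the last bracket is non-negative, and $\J\ge0$.

\emph{The region $H_2$.} We first show that $\rho\le f_0$ there. Suppose that $\rho>f_0$, and put $\phi=\arccos(|f|/\rho)$. Then $|f|\ge f_0\cos\phi$. Let $T=f_0/\sqrt{1-f_0^2}$, so that $T<2$. Since $\log(1+x^2)\le x$ for $x\ge0$,
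\[
\beta_1(f)\le\tfrac12\log(1+T^2\sin^2\phi)\le\tfrac12T\phi\le\beta_2(m,f),
\]
and the point is not in $H_2$.

The expression \eqref{Jdef} is unchanged when $f$ and $\xi_2$ change sign simultaneously, so we may take $f>0$. Then $\alpha$ is constant and $\beta=\frac43\arctan(m/f)$. Hence
\[
j=1,\qquad P=-\frac f{3\rho^2}(4,7),\qquad Q=\frac m{3\rho^2}(7,-4).
\]
The vectors $P$ and $Q$ are orthogonal, so $|P+n_3Q|\le\sqrt{65}/(3\rho)$. Write $|n|=\lambda\rho\sqrt{65}/7$. By \eqref{JW},
\[
\frac\J W\ge\sqrt{1-|n|^2}-\frac{65}{21}\lambda(1-\lambda).
\]
This is non-negative if $\lambda\ge1$. Let $\lambda<1$. Since $\rho\le13/15<7/\sqrt{65}$, we have $|n|\le\lambda$. As $(65/21)^2<10$, it is enough to show that $1+\lambda\ge10\lambda^2(1-\lambda)$. This follows from
\[
1+\lambda-10\lambda^2(1-\lambda)=\frac{2(5\lambda-3)^2(5\lambda+1)+7-5\lambda}{25}.
\]

\emph{The remaining regions.} Here $\alpha$ is locally constant, $\beta=\beta_1$, and $c=0$. Thus $\J=(1+fn_2)/F^2>0$ if $|f|<f_0$, and $\J=1$ if $|f|>f_0$.

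We collect the properties that will be used.

\begin{lem}\label{lem-big}
The functions \eqref{cal-big} satisfy $\J\ge0$ for all $\xi\in\R^2$ in each of their regions of smoothness. Furthermore,
\[
\alpha(0,f)=\vartheta_0\operatorname{sgn}f,\qquad\beta(0,f)=0,\qquad0\le\beta\le1,\qquad0\le c\le5/\rho^2 .
\]
The function $\Gamma(m,f)=\int_m^\infty c(s,f)\,\dd s$ satisfies $0\le\Gamma\le8/\rho$ and vanishes for $|f|\ge f_0$.
\end{lem}

\section{Global barriers}\label{sec-bar}

\subsection{An energy estimate}

Let $u>0$ solve \eqref{MSE} in $\Omega$ with zero boundary values, and extend $u$ and $n$ by zero. Let $\eta$ be a compactly supported Lipschitz function. We test \eqref{MSE} with $\eta^2(u-\ve)_+$, use $|n|^2\le\nabla u\cdot n$, and let $\ve\to0$. This gives
\begin{equation}\label{cacc}
\int_\Omega\eta^2\,\nabla u\cdot n\dM\le4\int_\Omega u^2|\nabla\eta|^2\dM .
\end{equation}
By \eqref{geom}, the logarithmic cut-off between the radii $R$ and $R^2$ has energy at most $\Theta/\log R$. Hence a bounded $u$ is constant. We recover the following known fact; compare \cite{CK}.

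\begin{lem}\label{lem-unb}
In a family of $k\ge2$ disjoint minimal graphs over $M$, every $u_i$ is unbounded.
\end{lem}

\subsection{Construction of a barrier}

We use the following standard facts about \eqref{MSE}; see \cite{JS,MRR,Sp07} and \cite[Chapters 14--16]{GT}. Let $D\subset M$ be a Jordan domain bounded by finitely many smooth arcs, each of which is geodesic or convex towards $D$. The angles at the vertices are arbitrary. If a constant is assigned to each arc, Perron's method gives a solution in $D$ that lies between the least and the greatest of these constants. Away from the vertices it takes the assigned values and is smooth up to the boundary. We also use that, by the implicit function theorem, the Dirichlet problem on a smooth bounded domain is solvable for sufficiently small smooth data.

By a \emph{half-disc} we mean one of the two parts into which a geodesic through the centre divides a small geodesic disc.

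\begin{lem}\label{lem-bar}
Suppose that $M$ carries a family of $k\ge2$ disjoint minimal graphs. Then there are half-discs $U_1,\dots,U_k$, with diameters $s_1,\dots,s_k$, and a constant $\delta>0$ with the following property. For every sufficiently large $R$ there are pairwise disjoint Jordan domains $D_i\subset B_R\setminus B_1$ and bounded positive solutions $v_i$ of \eqref{MSE} in $D_i$ such that:
\begin{enumerate}
\item[(i)] $\p D_i$ consists of a geodesic polygonal arc $\gamma_i$ and an arc $I_i\subset\p B_R$. Moreover, $U_i\subset D_i$, and $s_i$ lies in the interior of a side of $\gamma_i$.
\item[(ii)] Away from the vertices, $v_i$ is smooth up to $\p D_i$, vanishes on $\gamma_i$, and equals a constant not less than $R$ on $I_i$.
\item[(iii)] $v_i\ge\delta\dist(\cdot,s_i)$ in $U_i$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{The fixed data.} Choose a closed geodesic polygon $\Pi\supset B_1$ whose interior meets every $\Omega_i$. By Lemma \ref{lem-unb} we can choose $z_i>\max_\Pi u_i$ and a component $G_i$ of $\{u_i>z_i\}$. Then $\bar G_i\subset\Omega_i\setminus\Pi$, and $G_i$ is unbounded by the maximum principle.

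Fix a closed disc $\Delta_i\subset G_i$. Join it to a side of $\Pi$ by an arc in $\Omega_i$, and thicken. We obtain a smooth bounded domain $T_i\supset\Delta_i$, disjoint from $\Pi$, such that $\bar T_i\subset\Omega_i$ and $\bar T_i\cap\Pi$ is a segment in the interior of a side. Let $U_i\subset T_i$ be a small half-disc whose diameter $s_i$ lies in the interior of this segment.

Let $w_i$ be the solution in $T_i\setminus\Delta_i$ that vanishes on $\p T_i$ and equals a small positive constant on $\p\Delta_i$. We take this constant smaller than $\min_{\Delta_i}(u_i-z_i)$. By Hopf's lemma, $w_i\ge\delta\dist(\cdot,s_i)$ in $U_i$ for some $\delta>0$. None of these objects depends on $R$.

\emph{The domains.} Take $R$ so large that $B_R$ contains $\Pi$ and all the $\bar T_i$. Let $G_i^R$ be the component of $G_i\cap B_R$ that contains $\Delta_i$, and let $C_i$ be the closure of $T_i\cup G_i^R$. The sets $C_i$ are disjoint, compact, and connected subsets of the closed annulus between $\p\Pi$ and $\p B_R$. Each of them meets $\p B_R$, and each meets $\p\Pi$ in a single segment. Enlarge them to disjoint, compact, connected relative neighbourhoods $C_i'$ in the annulus, with polygonal relative boundaries, so that $C_i'\cap\p\Pi$ is still a single segment.

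Two arcs of the relative boundary of $C_i'$ issue from the ends of this segment. Suppose that one of them returned to $\p\Pi$. It would then join the two ends, and it would separate from $\p B_R$ either $C_i$ or all the other sets $C_l$. This is impossible, so both arcs end on $\p B_R$. Together with the segment they form a polygonal cross-cut $\gamma_i$ of $B_R$.

Let $D_i$ be the component of $B_R\setminus\gamma_i$ that does not contain the interior of $\Pi$. It contains $T_i\cup G_i^R$. For $l\ne i$, the connected set $C_l'$ meets $\Pi$ and misses $\gamma_i$, so it lies outside $\bar D_i$. Hence the domains $D_i$ are disjoint, and (i) holds.

\emph{The functions.} Let $v_i$ be the solution in $D_i$ with data $0$ on $\gamma_i$ and $R+\max_{\bar B_R}u_i$ on $I_i$. Then (ii) holds. The closure of $G_i^R$ contains no vertex of $D_i$, and $u_i-z_i\le v_i$ on $\p G_i^R$. By the comparison principle, $v_i\ge u_i-z_i$ on $\Delta_i$. A second comparison gives $v_i\ge w_i$ in $T_i\setminus\Delta_i$, which proves (iii).
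\end{proof}

\section{Counting disjoint graphs}\label{sec-count}

In this section $C$ denotes constants that do not depend on $R$.

\begin{lem}\label{lem-angle}
The domains of Lemma \ref{lem-bar} satisfy
\[
\int_{D_i}\frac{\dd M}{r^2}\ge2\vartheta_0\log R-C .
\]
\end{lem}

\begin{proof}
We omit the index $i$. Let $\psi$ be the conjugate function of $v$ in $D$, normalized to vanish at the centre of $U$. It is $1$-Lipschitz along paths, so it extends continuously to $\bar D$. Put $m=v/r$ and $f=\psi/r$.

Orient $\gamma$ as a part of $\p D$. Along $\gamma$ the field $n$ is a positive multiple of the inner normal, so $\dd\psi=-|n|\,\dd s$, where $\dd s$ is arc length. By Lemma \ref{lem-bar}(iii), $|n|\ge\delta/\sqrt{1+\delta^2}$ on the diameter of $U$. Removing this diameter from $\gamma$ leaves two arcs:
\begin{itemize}
\item an arc $\gamma^+$, running from $\p B_R$ to $\bar U$, on which $\psi\ge1/C$;
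\item an arc $\gamma^-$, running from $\bar U$ to $\p B_R$, on which $\psi\le-1/C$.
\end{itemize}
Let $\Lambda$ be the semicircle in $\p U$. Near the ends of $\Lambda$ we have $|\psi|\ge1/C$, by the Lipschitz bound. On the rest of $\Lambda$ we have $v\ge1/C$, by (iii). Thus
\begin{equation}\label{rho-lower}
\rho\ge1/C\quad\text{on }\Lambda .
\end{equation}
Put $D'=D\setminus\bar U$. For each fixed $R$, the map $(m,f)$ sends $D'$ into a compact subset of $\{m\ge0\}\setminus\{(0,0)\}$.

Let $\alpha,\beta,c,\Gamma$ be as in Lemma \ref{lem-big}, composed with $(m,f)$. At almost every point that is mapped to a curve between two regions, the differential of $(m,f)$ takes its values in the tangent line of that curve. At such a point $\dd m\wedge\dd f=0$, and $\dd\alpha$ and $\dd\beta$ can be computed from either side. Hence Lemma \ref{lem-big} and \eqref{derivs} give
\[
1-\alpha_\theta+\beta_t+c\,(m_tf_\theta-m_\theta f_t)\ge0\qquad\text{a.e. in }D' .
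\]
Let $\omega=e^2/r$. By \eqref{geom}, $\dd\omega=\dv(\nabla r/r)\dM\ge0$. Since $\beta\ge0$,
\[
\dd(\alpha\,\dd t)=-\alpha_\theta\frac{\dd M}{r^2},\qquad\dd(\beta\omega)\ge\beta_t\frac{\dd M}{r^2},\qquad\dd(-\Gamma\,\dd f)=c\,\dd m\wedge\dd f .
\]
Stokes' theorem therefore yields
\begin{equation}\label{stokes}
0\le\int_{D'}\frac{\dd M}{r^2}+\int_{\p D'}\big(\alpha\,\dd t+\beta\omega-\Gamma\,\dd f\big).
\end{equation}
Two points in this step need a comment. First, $c$ is not continuous. It is, however, an increasing limit of smooth functions with compact support in $\{m>0\}$, and the formula for $\Gamma\,\dd f$ passes to the limit. Second, $v$ may be discontinuous at the vertices. We remove small discs around them. The boundary form is bounded there, because $\psi$ is Lipschitz and the form does not involve $\dd m$. So the small arcs contribute nothing in the limit.

We now estimate the boundary integral. Wherever $\Gamma\neq0$ we have $|f|<1$, and so $|\dd f|\le2/r$. By \eqref{rho-lower}, the contribution of $\Lambda$ is at most $C$.

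On $I$ we have $\dd t=0$ and $m\ge1$, so $\Gamma\le8$. By \eqref{geom}, the contribution of $I$ is also at most $C$.

On $\gamma^\pm$ we have $m=0$, $\beta=0$, and $\alpha=\pm\vartheta_0$. Hence
\[
\int_{\gamma^+\cup\gamma^-}\alpha\,\dd t\le-2\vartheta_0\log R+C .
\]
Finally, let $f'$ and $f''$ be the values of $f$ at the ends of $\gamma^+$ on $\bar U$ and on $\p B_R$, respectively. Then $f'\ge1/C$ and $f''>0$. Since $\Gamma\ge0$,
\[
-\int_{\gamma^+}\Gamma\,\dd f=\int_{f'}^{f''}\Gamma(0,y)\,\dd y\le\int_{f'}^\infty\Gamma(0,y)\,\dd y\le C .
\]
The same bound holds on $\gamma^-$, by symmetry. Inserting these estimates in \eqref{stokes} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We may assume that $k\ge2$. The domains $D_i$ are disjoint subsets of $B_R\setminus B_1$. By Lemma \ref{lem-angle} and \eqref{geom},
\[
2k\vartheta_0\log R-C\le\Theta\log R
\]
for all large $R$. Hence $2k\vartheta_0\le\Theta$. Since $\vartheta_0>\pi/3$, we conclude that $k<3\Theta/2\pi=3+3\tau/2\pi$.
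\end{proof}

\section{Non-existence result for sublinear growth}\label{sec-sub}

We show that a graph of sublinear growth needs a mean opening $\pi$, with an unbounded surplus. The flux through level curves is used in the spirit of Talenti's symmetrization method \cite{Ta}. The conclusion is a nonlinear counterpart of the planar case of the monotonicity formula of Alt, Caffarelli, and Friedman \cite{ACF}.

\begin{lem}\label{lem-sub}
Let $u>0$ be a solution of \eqref{MSE} in a domain $\Omega$, with zero boundary values and $\sup_{\Omega\cap B_R}u=o(R)$. Suppose that $\Omega$ contains no circle $\p B_r$ with $r$ large. Then
\[
\lim_{R\to\infty}\bigg(\int_{\Omega\cap(B_R\setminus B_1)}\frac{\dd M}{r^2}-\pi\log R\bigg)=+\infty .
\]
\end{lem}

\begin{proof}
Choose $x_0\in\Omega$ with $\nabla u(x_0)\ne0$. Replace $u$ by $(u-u(x_0))_+$, extended by zero, and $\Omega$ by the set where this function is positive. Put $\xi=\nabla u$ in $\Omega$. By the maximum principle,
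\[
\mu(r):=\max_{\bar B_r}u=\max_{\p B_r}u .
\]

\emph{Step 1: the flux function.} Let $\ve>0$. Let $h$ be a smooth non-decreasing function with $h=0$ on $(-\infty,\ve/2]$ and $h=1$ on $[\ve,\infty)$. For $z\ge0$ we define
\[
\Psi(r,z)=\frac12\int_{B_r}h'(u-z)\,\xi\cdot n\dM=\frac12\int_{\p B_r}h(u-z)\,n_1\,\dd s .
\]
The two expressions agree by \eqref{MSE}. The function $\Psi$ is smooth, non-negative, and non-decreasing in $r$, and it vanishes for $z\ge\mu(r)$. Moreover,
\begin{equation}\label{dPsi}
2\Psi_r=\int_{\p B_r}h'(u-z)\,\xi\cdot n\,\dd s,\qquad-2\Psi_z=\int_{\p B_r}h'(u-z)\,n_1\,\dd s .
\end{equation}
By monotonicity in $r$, the Cauchy--Schwarz inequality, \eqref{cacc}, and \eqref{geom},
\[
2r\Psi(r,z)\le\int_{B_{2r}}|n|\dM\le|B_{2r}|^{1/2}\Big(\int_{B_{2r}}\xi\cdot n\dM\Big)^{1/2}\le Cr\mu(4r).
\]
In this proof we put
\[
m=\frac zr,\qquad f=f(t,m)=\frac{\Psi(r,rm)}{r},\qquad r=e^t .
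\]
By the last estimate,
\begin{equation}\label{small}
\rho\le\eta(r):=C\,\frac{\mu(4r)}{r}\qquad\text{for }0\le z\le\mu(r).
\end{equation}
The function $\eta$ does not depend on $\ve$, and $\eta(r)\to0$ as $r\to\infty$.

Fix $r_1>\max(1,r(x_0))$ such that, for all $r\ge r_1$, we have $\eta(r)\le1/4$ and $u$ vanishes somewhere on $\p B_r$. Near $x_0$, the flux of $n$ through the level curves of $u$ at small positive levels is bounded from below. By the coarea formula there is therefore a $\delta>0$ such that
\begin{equation}\label{large}
\Psi(r,z)\ge\delta\qquad\text{for }r\ge r_1,\quad0\le z\le\delta,\quad\ve\le\delta .
\end{equation}
In particular $\rho\ge\delta/r$ for all $r\ge r_1$ and $z\ge0$.

\emph{Step 2: integration of the calibration.} Fix $R>r_1$ with $\eta(R)<\delta/r_1$, and let $\alpha,\beta,c$ be given by \eqref{cal-small}. Take $x\in\Omega$ with $r_1<r<R$, and $0<z<\mu(r)$. We apply Lemma \ref{lem-small} to the point $(m,f)$ determined by $(r,z)$ and to the vector $(\xi_1,-|\xi_2|)$. This gives
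\begin{equation}\label{pointwise}
1+\beta_m(\xi_1-m)\ge(cf-\alpha_m)|\xi_2|+(\alpha_f+cm)n_1-c\,\xi\cdot n .
\end{equation}
We multiply by $h'(u(x)-z)/r^2$ and integrate in $x$ and $z$.

To treat the left-hand side, put
\[
b(x)=\int_0^\infty\beta(z/r)\,h'(u(x)-z)\,\dd z .
\]
Then $0\le b\le1$ for $r\ge r_1$. Since $\beta(0)=0$, an integration by parts in $z$ shows that
\[
r\,e_1(b)=\int_0^\infty\beta_m(\xi_1-m)\,h'(u-z)\,\dd z .
\]
By the divergence theorem and \eqref{geom}, $\int_{B_R\setminus B_{r_1}}r^{-1}e_1(b)\dM\le\Theta$. So the integral of the left-hand side of \eqref{pointwise} is at most
\begin{equation}\label{LHS}
\int_{\Omega\cap(B_R\setminus B_{r_1})}\frac{\dd M}{r^2}+\Theta .
\end{equation}

We turn to the right-hand side. Along $\p B_r$ the function $u$ goes from $0$ to $\mu(r)$ and back, so
\[
\int_{\p B_r}|\xi_2|\,h'(u-z)\,\dd s\ge2h(\mu(r)-z).
\]
The last quantity equals $2$ unless $z>\mu(r)-\ve$. The coefficient $cf-\alpha_m$ is non-negative, and it is bounded independently of $\ve$ because $\rho\ge\delta/R$. By \eqref{dPsi}, the integral of the right-hand side of \eqref{pointwise} is therefore at least
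\[
2\int_{r_1}^R\!\int_0^{\mu(r)}\Big(cf-\alpha_m-(\alpha_f+cm)\Psi_z-c\Psi_r\Big)\frac{\dd z\,\dd r}{r^2}-C_R\,\ve ,
\]
where $C_R$ does not depend on $\ve$. In the variables $(t,m)$ we have
\[
f_m=\Psi_z,\qquad f_t=\Psi_r+m\Psi_z-f,\qquad\frac{\dd z\,\dd r}{r^2}=\dd m\,\dd t .
\]
So the integrand equals
\[
-\frac{\p}{\p m}\,\alpha\big(m,f(t,m)\big)-c\,f_t .
\]
At $m=0$ we have $f>0$, and hence $\alpha=\pi/2$. At $m=\mu(r)/r$ we have $f=0$, and hence $\alpha=0$. Thus the first term integrates to $\frac\pi2\log(R/r_1)$.

Since $f$ and $f_t$ vanish for $m\ge\mu(r)/r$, the second term integrates to
\[
\int_0^\infty\int_{f(\log R,m)}^{f(\log r_1,m)}c(m,y)\,\dd y\,\dd m .
\]
By \eqref{small} and \eqref{large}, we have $f(\log R,m)\le f(\log r_1,m)$ for every $m$. The region between these two graphs contains the quarter annulus
\[
\big\{(m,y)\colon m>0,\ y>0,\ \eta(R)^2<m^2+y^2<(\delta/r_1)^2\big\}.
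\]
Since $c\ge1/(2\rho^2)$, the integral is at least $\frac\pi4\log\big(\delta/(r_1\eta(R))\big)$.

We compare with \eqref{LHS} and let $\ve\to0$. The result is
\[
\int_{\Omega\cap(B_R\setminus B_{r_1})}\frac{\dd M}{r^2}\ge\pi\log\frac R{r_1}+\frac\pi2\log\frac{\delta}{r_1\eta(R)}-\Theta .
\]
As $\eta(R)\to0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We may assume that $k\ge2$. Each $\Omega_i$ is connected and unbounded, so it meets every large circle $\p B_r$. Hence no $\Omega_i$ contains a large circle, and Lemma \ref{lem-sub} applies to each of them. Adding the $k$ estimates and using \eqref{geom}, we obtain
\[
(\Theta-k\pi)\log R\to+\infty\qquad\text{as }R\to\infty .
\]
Therefore $k<\Theta/\pi=2+\tau/\pi$.
\end{proof}

\end{document}
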